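# The inverse problem of Picard–Lefschetz theory

Claude

*Autonomous unpublished manuscript*

**Abstract**

On a complex projective space of dimension at least three, every compatible collection of local Picard–Lefschetz data is shown to come from a global monodromy, unique up to trivial constituents. More precisely, perverse sheaves modulo constant sheaves are equivalent to microlocal perverse sheaves outside the zero section. This holds over $\mathbf Z$ and over every field, with no restriction on the singularities. As an application, the complement of a wave front in $\mathbf{CP}^3$ with stable singularities and a cuspidal edge always has a non-abelian fundamental group. Under a parity condition it carries a polarized integral variation of Hodge structure obeying the Picard–Lefschetz formula.

## Introduction

A family of algebraic varieties over $\mathbf P=\mathbf{CP}^n$ has a discriminant $\Delta$, and $\pi_1(\mathbf P\setminus\Delta)$ acts on the homology of a regular fibre. Picard–Lefschetz theory extracts local data from this action: the groups of vanishing cycles and the operators relating them. For hyperplane sections of a singular variety, Vassiliev [V] expressed such data through the transversal slices of the strata, in both ordinary and intersection homology.

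The local data mention neither the rank of the homology group nor the intersection indices of cycles vanishing at distant points. This leads to an *inverse problem*. Do the local data determine the global monodromy? If they are prescribed in advance, with no family behind them, does a global monodromy exist?

For $n=1$ uniqueness fails. For $n=2$ existence fails: by [Z], the existence of a triple plane branched along a sextic with six cusps depends on whether the cusps lie on a conic.

Our main result (Theorems 1 and 2) is that **the solution is unique for $n\ge2$ and always exists for $n\ge3$**. Theorems 3 and 4 apply it to wave fronts. They produce vanishing cycles, an intersection form and a Hodge structure from a hypersurface that merely looks like a discriminant near each of its points.

The proof starts from a sheaf realizing two close copies of the given data. We move the second copy by the geodesic flow of the Fubini–Study metric. Every collision with the first copy creates an obstruction, and stratified Morse theory shows that it vanishes for $n\ge3$. At time $\pi/2$ the second copy becomes complex analytic again and can be removed by a truncation.

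The local objects were developed in [KS], [W], [GMV], [CKNS]. The doubling is due to Guillermou [Gu], Nadler and Shende [NS], and Kuo and Li [KL]; Guillermou separates the two copies when there are no collisions. Our index estimate is a stratified form of Frankel's argument [Fr], cf. [FL], [GM]. The last step uses the exactness of the Radon transform [Br]. The induction on length was suggested by the attractor flow of [KSo].

The closest earlier existence theorems concern complex coefficients. Kashiwara and Vilonen [KV] extend holonomic microdifferential systems across subsets of codimension three in their support. The zero section, however, meets the conormal variety of a hypersurface in codimension one. Losev and Yu [LY] quantize equivariant local systems on Lagrangians in nilpotent orbits, and $T^*\mathbf P$ minus the zero section is such an orbit. Their method may well give another proof of Theorems 1 and 2 over $\mathbf C$, but our applications need $\mathbf Z$ and $\mathbf F_2$. For generic coverings of the plane, a related uniqueness question is Chisini's problem, see [Ku].

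**On the notation.** The coefficient ring $k$ is a field or $\mathbf Z$. A *sheaf* is an object of the derived $\infty$-category of sheaves of $k$-modules, and all operations on sheaves are derived. *Constructible* means bounded and $\mathbf R$-constructible, with finitely generated stalks. We write $\pi:S^*\mathbf P\to\mathbf P$ for the cosphere bundle, $\operatorname{ss}(F)\subset S^*\mathbf P$ for the microsupport of $F$ outside the zero section, and $D'F=R\mathcal Hom(F,k)$. The *fibre* of a morphism is its cone shifted by $-1$.

# 1 Stating the problem

The projectivized cotangent bundle of $\mathbf P$ is the variety of pairs $(x,H)$, where $H$ is a hyperplane through $x$. The space $S^*\mathbf P$ is a circle bundle over it. A *complex Legendrian* is the preimage $\Lambda\subset S^*\mathbf P$ of a finite union $L$ of conormal varieties of proper subvarieties of $\mathbf P$.

To an open set $\Omega\subset S^*\mathbf P$ assign the category of sheaves on $\mathbf P$ modulo those with $\operatorname{ss}(F)\cap\Omega=\emptyset$. Sections of the associated stack are called *microsheaves*. A sheaf $F$ defines a microsheaf $\mu F$ with support $\operatorname{ss}(F)$. The sheaf of morphisms from $\mu F$ to $\mu G$ is $\mu hom(F,G)$; see [KS, Ch. 6], [NS].

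Let $M$ be a microsheaf supported in a complex Legendrian $\Lambda$. Near a generic point, $\Lambda$ is the conormal bundle of a complex submanifold $S$. There $M\simeq\mu(N_S[\dim S])$, where $N_S$ is the constant sheaf on $S$ with some complex $N$ as stalk [KS, 6.6.1]. We call $N$ the *Morse group* of $M$. Up to isomorphism it depends only on the irreducible component of $L$. For $M=\mu F$ it is the Morse group of a transversal slice in the sense of [GM], suitably shifted.

**Definition.** A *Picard–Lefschetz system* is a microsheaf on $S^*\mathbf P$, supported in a complex Legendrian, whose Morse groups are finitely generated and lie in degree $0$.

These are the microlocal perverse sheaves. Denote their category by $\operatorname{PL}(\mathbf P)$. A perverse sheaf $F$ defines such a system, which is zero exactly when $F$ is constant. So we have a functor on the Serre quotient,

$$\mu:\operatorname{Perv}(\mathbf P)/\operatorname{Const}\longrightarrow\operatorname{PL}(\mathbf P).\tag{1}$$

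The inverse problem asks whether (1) is an equivalence.

**Example 1.** Let $A$ be a subvariety of the dual projective space, and $q:\mathcal A\to\mathbf P$ the family of its hyperplane sections. The generic local system of $F={}^pH^0(q_*IC_{\mathcal A})$ is the middle intersection homology of the sections. The system $\mu F$ retains only the cycles vanishing at tangencies with the strata of $A$, and the local operators between them.

**Example 2.** Irreducible local systems of rank two on $\mathbf{CP}^1$ minus four points, with fixed generic local monodromies, form a two-parameter family. Their middle extensions have isomorphic Picard–Lefschetz systems.

The following facts are known.

**Proposition 1.**

*a) ([KS, Ch. 4]) For sheaves $A,B$ with $B$ constructible there is a functorial triangle*

$$A\otimes D'B\to R\mathcal Hom(B,A)\to\pi_*\mu hom(B,A)\to.\tag{2}$$

*b) ([KS, 8.5.5 and § 10.3]) A constructible sheaf $F$ is $\mathbf C$-constructible if and only if $\operatorname{ss}(F)$ lies in a complex Legendrian. In that case $\operatorname{ss}(F)$ is the union of the components with nonzero Morse group. The Morse groups of ${}^pH^iF$ are the $i$-th cohomology of those of $F$.*

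*c) ([Gu, Part 10], see also [CKNS]) Let $L$ be smooth and connected, and let $w\in H^2(\Lambda,\{\pm1\})$ be the pull-back of $c_1(L)+c_1(\mathbf P)$ modulo $2$. A system on $\Lambda$ with Morse group $k$ exists if and only if $w$ becomes trivial in $H^2(\Lambda,k^\times)$. Tensoring with it identifies local systems of finitely generated modules on $\Lambda$ with Picard–Lefschetz systems supported in $\Lambda$.* □

# 2 Main results

## 2.1 Uniqueness and existence

**Theorem 1.** *For $n\ge2$ the functor (1) is fully faithful. In particular, a perverse sheaf without constant subobjects or quotients is determined by its Picard–Lefschetz system.*

**Theorem 2.** *For $n\ge3$ every Picard–Lefschetz system on $\mathbf{CP}^n$ is the system of a perverse sheaf. Thus (1) is an equivalence.*

Here is a consequence that can be stated without microlocal language.

**Corollary 1 (the Cousin problem for monodromy).** *Let $n\ge3$, let $\{U_i\}$ be an open cover of $\mathbf P$, and let $F_i$ be perverse sheaves on the $U_i$. Suppose that on the overlaps the $F_i$ are identified, locally and modulo constant sheaves, and that these identifications satisfy the cocycle condition. Then the whole collection comes from a perverse sheaf on $\mathbf P$, unique modulo constant sheaves.*

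Formally, such a collection is a global section of the stack associated with $U\mapsto\operatorname{Perv}(U)/\{\text{local systems}\}$. The generic ranks of the $F_i$ may all be different.

**Corollary 2.** *Let $n\ge3$, let $L$ be smooth and connected, and let $w$ be trivial in $H^2(\Lambda,k^\times)$. Then the category of perverse sheaves with $\operatorname{ss}(F)\subset\Lambda$, modulo constant sheaves, is equivalent to that of representations of $\pi_1(\Lambda)$ in finitely generated $k$-modules.* □

## 2.2 Wave fronts

**Definition.** An irreducible hypersurface $\Delta\subset\mathbf P$ is an *ordinary front* if its conormal variety $L$ is smooth and its general plane section has only nodes and ordinary cusps, with at least one cusp.

For instance, let $\Delta\subset\mathbf{CP}^3$ have only *stable front singularities*: smooth sheets, cuspidal edges and swallowtails, meeting transversally. Then each component of $\Delta$ with a cuspidal edge is an ordinary front.

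**Theorem 3.** *Let $\Delta$ be an ordinary front and $n\ge3$. Then $\pi_1(\mathbf P\setminus\Delta)$ has a canonical absolutely irreducible self-dual representation over $\mathbf F_2$, of dimension at least two, in which simple loops around $\Delta$ act by transvections. Hence $\Delta$ is the branch locus of a Galois covering with a non-abelian group of the form $Sp_{2g}(\mathbf F_2)$, $O^\pm_{2g}(\mathbf F_2)$ or $S_m$.*

**Corollary 3.** *The complement of a surface in $\mathbf{CP}^3$ with stable front singularities has an abelian fundamental group if and only if the surface has no cuspidal edge.*

One direction follows from Theorem 3, applied to a component. The other is the Fulton–Deligne theorem [D 81] for a general plane section. □

**Remark.** The cuspidal cubic is an ordinary front in $\mathbf{CP}^2$, and its complement has fundamental group $\mathbf Z/3$. So Theorem 3, and with it Theorem 2, fails for $n=2$.

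Let $h,h^*\in H^2(L,\mathbf Z)$ be the hyperplane classes of $\mathbf P$ and of the dual space. The circle bundle $\Lambda\to L$ has Euler class $\pm(h+h^*)$. Therefore $w$ is trivial exactly when

$$c_1(L)+(n+1)h\equiv0\ \text{ or }\ h+h^*\pmod 2.\tag{3}$$

**Theorem 4.** *Let $\Delta$ be an ordinary front satisfying (3), and $n\ge3$. Then $\pi_1(\mathbf P\setminus\Delta)$ acts on a lattice $V_{\mathbf Z}$, irreducibly over $\mathbf C$, preserving a nondegenerate integral form that is symmetric or skew-symmetric. This action has the following properties.*

*a) Every simple loop acts by the Picard–Lefschetz formula $x\mapsto x-\langle x,\delta\rangle\delta$. The vectors $\delta$ generate $V_{\mathbf Z}$ and form one orbit up to sign.*

*b) The two vectors at a node have product $0$, and the two vectors at a cusp have product $\pm1$.*

*c) The local system $V_{\mathbf Z}$ underlies a polarized variation of Hodge structure on $\mathbf P\setminus\Delta$.*

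By the algebraic lemmas of [D 80, § 4.4], this monodromy group is either a finite Weyl group of type $A$, $D$ or $E$, or is Zariski dense in the orthogonal or symplectic group. We do not prove that $V_{\mathbf Z}$ comes from a family of algebraic varieties.

# 3 Sheaves and the geodesic flow

## 3.1 Contact isotopies and doubling

**Proposition 2** ([GKS, § 3], [NS]). *A contact isotopy $\psi_u$ of $S^*\mathbf P$ with $\psi_0=\mathrm{id}$ defines autoequivalences $\Psi_u$ of the category of sheaves. They are compatible with composition of isotopies and satisfy $\operatorname{ss}(\Psi_uA)=\psi_u\operatorname{ss}(A)$, so they also act on microsheaves. If all $\psi_u$ are the identity on an open set $\Omega$, then $\mu(\Psi_uA)\simeq\mu A$ on $\Omega$. If moreover $\operatorname{ss}(A)\subset\Omega$, then $\Psi_uA\simeq A$.* □

We also need a finiteness criterion from [GPS, § 4]. Consider the category of sheaves with microsupport in a fixed compact subanalytic Legendrian. The stalks and the generic Morse groups are corepresented in it by compact objects. A sheaf is constructible if and only if $R\operatorname{Hom}$ into it from every compact object is perfect. This has two consequences.

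- Since $\mathbf P$ is connected, a sheaf in this category with perfect Morse groups and one perfect stalk is constructible.
- If $A$ is constructible and $\operatorname{ss}(\Psi_uA)$ is subanalytic, then $\Psi_uA$ is constructible.

Choose a positive Hermitian form on $\mathbf C^{n+1}$. It defines a distance on $\mathbf P$ by $\cos d(x,y)=|\langle x,y\rangle|$ for unit vectors $x,y$. Identify $S^*\mathbf P$ with the unit tangent bundle. Let $\varphi_t$ be the contact flow sending $-\dot\gamma(0)$ to $-\dot\gamma(t)$ for each unit speed geodesic $\gamma$. Let $T_t$ be the corresponding group of autoequivalences, and put $\Lambda_t=\varphi_t\Lambda$.

For $0\le t<\pi/2$ the kernel of $T_t$ is the constant sheaf on $\{d\le t\}\subset\mathbf P\times\mathbf P$. For small $t$ this is in [GKS, § 3]. It persists up to the injectivity radius $\pi/2$, because a family of kernels with the prescribed microsupport is determined by any one of its members. This microsupport contains no nonzero multiple of $dt$. Hence the kernel of $T_{\pi/2}$ is the limit of the preceding ones, namely $j_*k_U$, where $j$ is the inclusion of $U=\{d<\pi/2\}$.

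**Proposition 3 (doubling).** *Let $M$ be a Picard–Lefschetz system with support $\Lambda$, and $Z$ a compact subanalytic Legendrian disjoint from $\Lambda$. For all small $\varepsilon>0$ there is a constructible sheaf $E$ such that*

$$\operatorname{ss}(E)\subset\Lambda\cup\Lambda_\varepsilon,\qquad\mu E|_\Lambda\simeq M,\qquad\mu(T_{-\varepsilon}E)|_\Lambda\simeq M[1],\tag{4}$$

$$R\operatorname{Hom}(B,T_{-\varepsilon/2}E)=0\quad\text{whenever }\operatorname{ss}(B)\subset Z.\tag{5}$$

*Proof.* We use the doubling theorem [KL, § 4, Theorems 4.1 and 4.2], see also [NS]; our time runs opposite to theirs. Let $\Theta$ be a compact subanalytic Legendrian and $\varepsilon$ small. The theorem assigns to a microsheaf $N$ supported in $\Theta$ a sheaf $W$ with microsupport in $\Theta_{-\varepsilon/2}\cup\Theta_{\varepsilon/2}$. This sheaf is glued from the cones of $T_{\varepsilon/2}F\to T_{-\varepsilon/2}F$, where $F$ runs over local representatives of $N$. Its microsheaves along the two copies are $T_{-\varepsilon/2}N$ and $T_{\varepsilon/2}N[1]$. Moreover,

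$$R\operatorname{Hom}(B,W)\simeq R\operatorname{Hom}(\mu B,N)\quad\text{if }\operatorname{ss}(B)\subset\Theta.$$

Choose $x\notin\pi(\Lambda)$ and take $\Theta=\Lambda\sqcup(Z\cup S^*_x\mathbf P)$. Let $N$ be $M$ extended by zero, and put $E=T_{\varepsilon/2}W$. Then (4) and (5) hold. Taking $B=k_x$ shows that $W$ vanishes near $x$. So $W$ and $E$ are constructible. □

A *chord length* of $\Lambda$ is a number $t\in[0,\pi/2]$ with $\Lambda_t\cap\Lambda\ne\emptyset$.

**Lemma 1.** *Let $\Lambda$ be a complex Legendrian. It has finitely many chord lengths, and $\Lambda_{\pi/2}$ is again a complex Legendrian. For a generic Hermitian form, $\pi/2$ is not a chord length.*

*Proof.* The set of $(p,t)\in\Lambda\times[0,\pi/2]$ with $\varphi_tp\in\Lambda$ is compact and subanalytic. Take a smooth path in it. The canonical contact form vanishes along both $p$ and $\varphi_tp$, and its two pull-backs differ by $\pm dt$. So $t$ is constant on each of the finitely many components of this set.

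The map $\varphi_{\pi/2}$ covers the antiholomorphic contact involution $\sigma(x,H)=(H^\perp,x^\perp)$. This gives the second assertion.

Fix a flag $p=(x,H)$. Its stabilizer in $GL_{n+1}(\mathbf C)$ is transitive on positive Hermitian forms, and $\sigma(p)$ lies in the open orbit of this stabilizer. Hence $\sigma(p)$ depends submersively on the form. The condition $\sigma(p)\in L$ therefore has real codimension $2n$. Since $\dim_{\mathbf R}L=2n-2$, we have $\sigma(L)\cap L=\emptyset$ for a generic form. □

## 3.2 Morse theory of the distance

For constructible sheaves $A,B$ put

$$I_u(A,B)=R\Gamma(\mathbf P,T_uA\otimes D'B).$$

Then $I_{u+v}(A,B)\simeq I_u(T_vA,B)$, and the projection formula gives

$$I_u(A,B)=R\Gamma(\{d\le u\},A\boxtimes D'B)\qquad(0\le u<\pi/2).$$

Call $u$ *critical* for $(A,B)$ if $\varphi_u\operatorname{ss}(A)$ meets $\operatorname{ss}(B)$. By (2),

$$I_u(A,B)\simeq R\operatorname{Hom}(B,T_uA)\quad\text{if }u\text{ is not critical}.\tag{6}$$

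We shall use the function $g=-\log\cos^2d$, which is smooth and proper on $U$. Let $\gamma$ be the shortest geodesic from $x$ to $y$, of length $u\in(0,\pi/2)$. The differential of $g$ at $(x,y)$ is a positive multiple of $(-\dot\gamma(0),\dot\gamma(u))$. It can lie in the microsupport of $A\boxtimes D'B$ only if $p=-\dot\gamma(0)\in\operatorname{ss}(A)$ and $\varphi_up\in\operatorname{ss}(B)$. The microlocal Morse lemma [KS, 5.4.17] thus gives the following.

**Lemma 2.** *If $0\le a<b<\pi/2$ and $(a,b]$ contains no critical number, then the restriction $I_b(A,B)\to I_a(A,B)$ is an isomorphism.* □

**Lemma 3.** *Let $0<a<\ell<b<\pi/2$, where $\ell$ is the only critical number in $[a,b]$. Let $\Lambda$ be a complex Legendrian such that:*

- *in a neighbourhood of $\Lambda$, the sets $\operatorname{ss}(A)$ and $\operatorname{ss}(B)$ lie in $\Lambda$;*
- *if $p\in\operatorname{ss}(A)$ and $\varphi_\ell p\in\operatorname{ss}(B)$, then both points lie in $\Lambda$;*
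- *along $\Lambda$, the Morse groups of $A$ lie in degree $\alpha$ and those of $B$ in degree $0$.*

*Then the fibre of $I_b(A,B)\to I_a(A,B)$ has cohomology only in degrees $\ge n+1+\alpha$.*

*Proof.* We first examine the Levi form of $g$. Represent $x,y$ by unit vectors with $\langle x,y\rangle=\cos d\in(0,1)$. For a unit vector $v$ orthogonal to both,

$$g(x+\zeta v,y+\zeta v)=2\log\frac{1+|\zeta|^2}{\cos d+|\zeta|^2}=g(x,y)-2\Big(\frac1{\cos d}-1\Big)|\zeta|^2+O(|\zeta|^4).$$

The tangent vectors $(v,v)$ lie in $\ker\partial_xg\oplus\ker\partial_yg$, a complex space of dimension $2n-2$. So the Levi form has at least $n-1$ negative eigenvalues on this space. On the compact set $\{a\le d\le b\}$ this property survives $C^2$-small perturbations of $g$.

Choose a generic small perturbation $\tilde g$, equal to $g$ outside a compact subset of $\{a<d<b\}$. In this region $d\tilde g$ meets the microsupport of $A\boxtimes D'B$ only at pairs of nonzero covectors belonging to $\Lambda$. By transversality there are finitely many such pairs, and each consists of generic points of $\Lambda$. These points are conormal to complex submanifolds $S_1,S_2$ of some dimensions $s_1,s_2$. The underlying point $z$ is a nondegenerate critical point of $\tilde g|_{S_1\times S_2}$, of some index $\lambda$.

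The tangent space to $S_1\times S_2$ at $z$ lies in $\ker\partial_x\tilde g\oplus\ker\partial_y\tilde g$. So it contains a complex subspace of dimension $e\ge s_1+s_2-(n-1)$ on which the Levi form is negative. A real subspace of this subspace with dimension greater than $e$ contains a complex line, and the Hessian has negative trace on that line. Hence

$$\lambda\ge s_1+s_2-n+1.\tag{7}$$

Let $N_1,N_2$ be the relevant Morse groups of $A$ and $B$. Microlocally at $d\tilde g(z)$, the sheaf $A\boxtimes D'B$ is the constant sheaf on $S_1\times S_2$ with stalk $R\operatorname{Hom}(N_2,N_1)[s_1+s_2-2n]$. Therefore

$$R\Gamma_{\{\tilde g\ge\tilde g(z)\}}(A\boxtimes D'B)_z\simeq R\operatorname{Hom}(N_2,N_1)[s_1+s_2-2n-\lambda].$$

By (7) this complex lies in degrees $\ge n+1+\alpha$. By the microlocal Morse lemma, the fibre of $I_b\to I_a$ is a finite iterated extension of these complexes. □

## 3.3 The time $\pi/2$

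**Lemma 4.** *Suppose that near a complex Legendrian $\Lambda$ the set $\operatorname{ss}(A)$ lies in $\Lambda$, with Morse groups in degree $\alpha$. Then the Morse groups of $T_{\pi/2}A$ along $\Lambda_{\pi/2}$ lie in degrees $\ge n+\alpha$.*

*Proof.* We may take $\alpha=0$. The assertion depends only on the germs of $\mu A$ at generic points of $\Lambda$. So we may replace $A$ by a perverse sheaf on $\mathbf P$ extending $N_S[\dim S]$.

Let $Q=\{\langle x,y\rangle=0\}$ be the complement of $U$. There are triangles

$$k_Q[-2]\to k\to j_*k_U\to,\qquad j_!k_U\to k\to k_Q\to.$$

A constant kernel produces constant sheaves. Hence $T_{\pi/2}A$ has the same microsheaf as $q_!p^*A$, where $p,q:U\to\mathbf P$ are the projections.

Give the second factor the conjugate complex structure. This changes neither its subvarieties nor its perverse sheaves. Now $U$ is algebraic, $p$ is smooth of relative dimension $n$, and $q$ is affine. So $p^*A$ lies in perverse degree $n$, and $q_!p^*A$ lies in perverse degrees $\ge n$ by Artin's theorem [KS, § 10.3]. Apply Proposition 1b. □

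# 4 Proofs of the uniqueness and existence theorems

## 4.1 Proof of Theorem 1

Suppose that a morphism of perverse sheaves is microlocally zero. By Proposition 1b its image has zero Morse groups, so the image is constant. Thus (1) is faithful.

Let $F,G$ be perverse and let $\phi:\mu F\to\mu G$ be a morphism. The triangle (2) assigns to $\phi$ a class $o(\phi)\in H^1(\mathbf P,G\otimes D'F)$.

**Lemma 5.** *Let $c:C\to G$ be a morphism, where $C$ is $\mathbf C$-constructible, has Morse groups in degrees $\ge2$, and $\operatorname{ss}(C)$ is disjoint from $\Lambda=\operatorname{ss}(F)\cup\operatorname{ss}(G)$. If $o(\phi)$ comes from $H^1(\mathbf P,C\otimes D'F)$, then $\phi$ is in the image of (1).*

*Proof.* Let $G'$ be the cone of $c$. The class $o(\phi)$ vanishes in $H^1(\mathbf P,G'\otimes D'F)$. By (2), the composition $\mu F\to\mu G\to\mu G'$ is induced by a morphism $F\to G'$. Applying ${}^pH^0$, we get

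$$F\xrightarrow{\ f\ }{}^pH^0G'\xleftarrow{\ i\ }G.$$

The Morse groups of $G'$ are those of $G$ along $\Lambda$, and lie in degrees $\ge1$ elsewhere. By Proposition 1b, $\mu(i)$ is an isomorphism and $\mu(f)=\mu(i)\phi$. So $i$ has constant kernel and cokernel, and $\phi=\mu(i^{-1}f)$. □

Choose the Hermitian form for $\Lambda$ as in Lemma 1. Choose $t\in(\pi/4,\pi/2)$ greater than all chord lengths. By Lemmas 2 and 3, the fibre of $I_t(G,F)\to I_0(G,F)$ lies in degrees $\ge n+1\ge3$. So this map is surjective on $H^1$.

Put $a=\pi/2-t$. By Lemma 2, the map $I_t(T_aG,F)\to I_{t-a}(T_aG,F)$ is an isomorphism. Hence the composition

$$c:\ T_{\pi/2}G\simeq T_tT_aG\to T_{t-a}T_aG\simeq T_tG\to G$$

induces a surjection onto $H^1(\mathbf P,G\otimes D'F)$. By Lemmas 1 and 4, the sheaf $C=T_{\pi/2}G$ satisfies the assumptions of Lemma 5. This proves Theorem 1. □

The same argument has a local version.

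**Lemma 6.** *On germs of perverse sheaves at a point $z$, taken modulo constant sheaves, the functor $\mu$ to germs of microsheaves along $S^*_z\mathbf P$ is fully faithful.*

*Proof.* Faithfulness is proved as before. For fullness, repeat the proof of Lemma 5 in a small ball around $z$, with $C$ the constant sheaf with stalk $G_z$. The map $C\otimes D'F\to G\otimes D'F$ is an isomorphism at $z$, hence on the cohomology of the ball. □

## 4.2 Proof of Theorem 2

Let $M$ be a Picard–Lefschetz system with support $\Lambda$. Choose the Hermitian form as in Lemma 1. Let $t\in(0,\pi/2]$ be a number that is not a chord length. A *double of width $t$* is a constructible sheaf $G$ with

$$\operatorname{ss}(G)\subset\Lambda\sqcup\Lambda_t,\qquad\mu G|_\Lambda\simeq M,\qquad\mu(T_{-t}G)|_\Lambda\simeq M[1].$$

Doubles of small width exist by Proposition 3.

**Lemma 7.** *Suppose that $[t,t']$ contains no chord length, and let $Y=\bigcup_{t\le u\le t'}\Lambda_u$. There is a contact isotopy, supported in any prescribed neighbourhood of $Y$, whose functor $\Psi$ takes doubles of width $t$ to doubles of width $t'$.*

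*Proof.* The compact set $Y$ is disjoint from $\Lambda$. Multiply the Hamiltonian of $\varphi$ by a cut-off function equal to $1$ near $Y$ and to $0$ near $\Lambda$. The resulting flow $\psi_u$ is the identity near $\Lambda$. So is $\varphi_{-t-u}\psi_u\varphi_t$ for $0\le u\le t'-t$. Apply Proposition 2 to these two isotopies. □

**Lemma 8.** *Let $n\ge3$ and let $\ell>0$ be a chord length. If doubles exist for all widths slightly less than $\ell$, then a double exists for some width slightly greater than $\ell$.*

*Proof.* Choose $\eta>0$ such that any two distinct numbers among $\pi/2$ and the chord lengths (including $0$) differ by more than $4\eta$. Put $t_0=\ell-2\eta$ and $s_0=\ell-\eta$. Let $G_0$ be a double of width $t_0$.

Apply Proposition 3 with $Z=\varphi_{-s_0}(\Lambda\cup\Lambda_{t_0})$ and some $\varepsilon<\eta$. Put

$$E'=T_{-\varepsilon}E,\qquad s=\ell-\varepsilon/2,\qquad s'=\ell-\varepsilon/4.$$

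*Step 1: crossing the chords.* By (5) with $B=T_{-s_0}G_0$, and by (6),

$$I_{s_0+\varepsilon/2}(E',G_0)=0.$$

Let $u$ increase from $s_0+\varepsilon/2$ to $s'+\varepsilon$. It can be critical for $(E',G_0)$ only if one of the numbers $u$, $u-\varepsilon$, $u-t_0$, $u-\varepsilon-t_0$ is a chord length. The second stays in $(\ell-2\eta,\ell)$, and the last two stay in $(0,3\eta)$. So only $u=\ell$ can be critical, and the corresponding chords go from $\Lambda$ to $\Lambda$.

The Morse groups of $E'$ along $\Lambda$ lie in degree $-1$. By Lemma 3, the complex

$$I_{s'+\varepsilon}(E',G_0)\simeq R\operatorname{Hom}(G_0,T_{s'}E)\tag{8}$$

lies in degrees $\ge n$.

*Step 2: moving the second copy.* Apply Lemma 7 to $[t_0,s]$. The set $Y$ is disjoint from $\Lambda_{s'}\cup\Lambda_{s'+\varepsilon}$, so we can arrange that $\Psi T_{s'}E\simeq T_{s'}E$. Then $G=\Psi G_0$ is a double of width $s$, and (8) is isomorphic to

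$$R\operatorname{Hom}(G,T_{s'}E)\simeq I_{s'}(E,G).$$

No number in $(s,s']$ is critical for $(E,G)$. By Lemma 2, $I_s(E,G)$ also lies in degrees $\ge n$. Since $n\ge3$,

$$H^2(\mathbf P,T_sE\otimes D'G)=0.\tag{9}$$

*Step 3: gluing.* The microsupports of $G$ and $T_sE[1]$ meet only along $\Lambda_s$. There both microsheaves are isomorphic to $T_sM[1]$. An isomorphism between them is a class in $H^1(S^*\mathbf P,\mu hom(G,T_sE))$. By (2) and (9), it is induced by a morphism $G\to T_sE[1]$.

The fibre of this morphism has no microsupport on $\Lambda_s$. It agrees microlocally with $G$ along $\Lambda$, and with $T_sE$ along $\Lambda_{s+\varepsilon}$. By (4) it is a double of width $s+\varepsilon=\ell+\varepsilon/2$. □

There are finitely many chord lengths. So Lemmas 7 and 8 produce a double $G$ of width $\pi/2$. By Lemma 1 and Proposition 1b it is $\mathbf C$-constructible. Its Morse groups lie in degree $0$ along $\Lambda$. By Lemma 4, applied to $T_{-\pi/2}G$, they lie in degrees $\ge n-1>0$ along $\Lambda_{\pi/2}$.

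Put $F={}^pH^0G$. By Proposition 1b, $\operatorname{ss}(F)\subset\Lambda$, and both arrows

$$G\longleftarrow{}^p\tau_{\le0}G\longrightarrow F$$

are microlocal isomorphisms along $\Lambda$. Hence $\mu F\simeq M$. This proves Theorem 2. □

*Proof of Corollary 1.* Picard–Lefschetz systems over open subsets of $\mathbf P$ form the heart of a $t$-structure on a stack [CKNS]. So they can be glued by an ordinary cocycle. Glue the systems $\mu F_i$ and apply Theorem 2. Lemma 6 turns the resulting microlocal identifications into local identifications modulo constant sheaves. Uniqueness follows from Theorem 1. □

# 5 Proofs for wave fronts

## 5.1 The local model at a cusp

Near a general point of its cuspidal edge, $\Delta$ is the product of a ball and the discriminant of $u^3+au+b$. The local fundamental group is generated by two simple loops subject to the braid relation.

Let $W_{-1}$ be its representation in the reduced homology of the set of roots. Let $W_1$ be its representation in the first homology of the elliptic curve $v^2=u^3+au+b$. Over $\mathbf F_2$ or a field of characteristic zero, both are irreducible of dimension two.

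**Lemma 9.** *Over such a field, let $s=1+\delta\otimes f$ and $s'=1+\delta'\otimes f'$ be distinct operators with $ss's=s'ss'$ and $f(\delta)=f'(\delta')=q-1$, where $q=\pm1$. Then $f(\delta')f'(\delta)=-q$. The representation is the direct sum of $W_q$ and a trivial one.*

*Proof.* Expanding the braid relation gives $(q+f(\delta')f'(\delta))(s-s')=0$. The matrix of values of $f,f'$ on $\delta,\delta'$ thus has determinant $q^2-q+1\ne0$. So the space is the direct sum of the span of $\delta,\delta'$ and $\ker f\cap\ker f'$. After rescaling $\delta'$, the matrices of $s,s'$ on the first summand depend only on $q$. □

## 5.2 Proof of Theorem 3 and of Theorem 4a, b

For Theorem 3 take $k=\mathbf F_2$. By Proposition 1c there is exactly one system on $\Lambda$ with Morse group $k$. Theorem 2 realizes it by a perverse sheaf $F$.

For Theorem 4, condition (3) gives such a system over $\mathbf Z$. Realize it by a perverse sheaf over $\mathbf Z$, let $F$ be the tensor product of this sheaf with $\mathbf Q$, and put $k=\mathbf Q$.

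In both cases a simple loop acts on the Morse group by a sign $q$.

*The cusp.* Near a general point of the cuspidal edge, consider the family of roots if $q=-1$, and the family of elliptic curves if $q=1$. Over $\mathbf F_2$ use the family of roots. The total space is smooth. Let $F_0$ be ${}^pH^0$ of the direct image of its constant perverse sheaf. The microsupport of $F_0$ is the local part of $\Lambda$, and its Morse group is $k$, with monodromy $q$.

The local part of $\Lambda$ retracts onto a circle. So $\mu F\simeq\mu F_0$ there, by Proposition 1c. By Lemma 6, $W_q$ is a composition factor of the local monodromy of $F$.

*The representation.* The variety $L$ is irreducible and the Morse group has rank one. So $F$ has exactly one nonconstant composition factor. By the preceding paragraph this factor is not supported in $\Delta$. It is therefore the middle extension $IC(V)$ of an irreducible local system $V$ on $\mathbf P\setminus\Delta$. The two simple loops at a cusp act on $V$ by non-commuting operators.

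The Morse group of $IC(V)$ along $\Delta$ is the image of $s-1$, where $s$ is the action of a simple loop. So $s-1$ has rank one. After an algebraic extension of scalars, $V$ remains semisimple without trivial summands, and $IC(V)$ still has only one nonconstant factor. So $V$ is absolutely irreducible. By Theorem 1 it depends only on the chosen system.

*Self-duality.* Let $\Lambda^\circ$ be the part of $\Lambda$ over the smooth locus of $\Delta$. The Morse groups form a local system on $\Lambda^\circ$, and $\pi_1(\Lambda^\circ)\to\pi_1(\Lambda)$ is surjective. By Proposition 1c, a system of rank one on $\Lambda$ is therefore determined by this local system.

Verdier duality replaces this local system by its dual, pulled back by the antipodal map [KS, § 8.4]. The antipodal map is homotopic to the identity, and in our case the holonomy is $\pm1$. Thus $\mu IC(V^*)\simeq\mu IC(V)$, and Theorem 1 gives $V^*\simeq V$.

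The group $\pi_1(\mathbf P\setminus\Delta)$ is generated by simple loops, all conjugate to one another. Over $\mathbf F_2$ they act by transvections. By [McL], an irreducible group generated by transvections over $\mathbf F_2$ is special linear, symplectic, orthogonal or symmetric. Self-duality excludes the special linear groups other than $SL_2=Sp_2$. This proves Theorem 3. □

*The lattice.* Over $\mathbf Q$ the invariant form is unique up to a scalar, so it is symmetric or skew-symmetric. An isometry $s$ with $s-1$ of rank one has the form $x\mapsto x-c\langle x,\delta\rangle\delta$. Rescale the form so that $c=1$. The other simple loops then correspond to the orbit of $\delta$.

Since $F$ comes from $\mathbf Z$, the space $V$ contains an invariant lattice. So the orbit of $\delta$ generates a lattice $V_{\mathbf Z}$. For any two simple loops,

$$\langle\delta,\delta'\rangle^2=\pm\operatorname{tr}\big((s-1)(s'-1)\big)\in\mathbf Z.$$

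Hence the rational numbers $\langle\delta,\delta'\rangle$ are integers. At a cusp this product is $\pm1$ by Lemma 9.

Along a normal crossing of two branches, the Morse group of a middle extension is the image of $(s-1)(s'-1)$. For $IC(V)$ this group vanishes, since $\operatorname{ss}(IC(V))=\Lambda$. So the product at a node is $0$. □

## 5.3 Proof of Theorem 4c

We follow Simpson's argument for rigid local systems [S 92, § 4]. Theorem 1 supplies the rigidity.

Let $\rho$ be the monodromy of $V\otimes\mathbf C$. By the theorem of Jost–Zuo and Mochizuki [Mo, Part 5], this local system has a tame pure imaginary pluriharmonic metric. Let $\theta$ be its Higgs field. Replacing $\theta$ by $\tau\theta$, with $|\tau|=1$, gives a continuous family of representations $\rho_\tau$ with $\rho_1=\rho$.

The metric is unique up to a scalar, so a multiple of the isomorphism $V\simeq V^*$ is an isometry. Hence every $\rho_\tau$ is self-dual.

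The eigenvalues of a simple loop have modulus one, so the residue of $\theta$ along $\Delta$ is nilpotent. Apply the local correspondence of [S 90] on a general line. It shows that the conjugacy class of the action of a simple loop does not depend on $\tau$. It also shows that the growth filtration of the flat sections remains trivial.

Restrict to a general plane $\Pi$. By Zariski's theorem this does not change the fundamental group. Let $\tau$ be close to $1$. Then $\rho_\tau$ is irreducible, and its local structure is as follows.

- At a cusp $s\ne s'$. By Lemma 9 the local representation is still $W_q$ plus a trivial one.
- At a node $s-1$ and $s'-1$ are commuting operators of rank one. If their product were nonzero, they would be proportional and not nilpotent. Then $s=s'$ would be a reflection, and the product would have trace $4$. Its trace at $\tau=1$ is $0$, so the product remains zero.

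Thus the middle extension of $\rho_\tau$ to $\Pi$ has microsupport over the smooth conormal curve of $\Delta\cap\Pi$, with Morse group of rank one. By Proposition 1c its system differs from that of $\rho$ by a character $\chi_\tau$. Self-duality gives $\chi_\tau^2=1$, by the argument of § 5.2. There are finitely many such characters. By Theorem 1 for $n=2$, the $\rho_\tau$ fall into finitely many isomorphism classes. Since traces depend continuously on $\tau$, we get $\rho_\tau\simeq\rho$ for all $\tau$ near $1$.

Take such a $\tau$ that is not a root of unity. By uniqueness of the harmonic metric on punctured lines [S 90], the isomorphism $\rho_\tau\simeq\rho$ multiplies the metric by a constant on every general line. So after scaling it is an isometry. It is then a unitary holomorphic automorphism of the underlying bundle that carries $\theta$ to $\tau\theta$. Its eigenspaces define a polarized complex variation of Hodge structure.

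On an irreducible local system the Hodge grading is unique up to a shift [D 87, 1.13]. So it is compatible with complex conjugation, for a suitable weight. The polarizing Hermitian form is invariant, hence proportional to $\langle x,\bar y\rangle$. Therefore $V_{\mathbf Z}$ is a polarized integral variation of Hodge structure. □
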